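# A linear light cone for lattice φ⁴ theory, uniformly in the state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Lieb–Robinson bound with a strictly linear light cone for the quantum lattice φ⁴ model in every dimension, and for every confining polynomial potential of degree at least four. The bound holds in operator norm, so the velocity does not depend on the state or its energy. In particular, $\|[q_x(t),q_y]\|\le Ce^{v|t|-|x-y|}$. As a consequence, the infinite-volume dynamics exists as a norm limit. The last step of the proof parallels the journey method that Jacquet, Mans and Rodolakis used to bound the speed of information in mobile networks.

## 1. Introduction

### 1.1 The problem

Let $\Lambda$ be a finite set with a metric $d$. Let $V$ be a real polynomial of degree $2k\ge4$ with positive leading coefficient. After adding a constant, we assume $V\ge1$. On $L^2(\mathbb R^\Lambda)$ consider

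$$H=\sum_x h_x+\frac12\sum_{x,y}J_{xy}q_xq_y,\qquad h=\frac{p^2}2+V(q),$$

where $J$ is real and symmetric and

$$\max_x\sum_y|J_{xy}|e^{d(x,y)}\le J_*.\tag{1}$$

The potential is bounded below, so $H$ is essentially self-adjoint on the Schwartz space $\mathcal S$. Put $\tau_t(A)=e^{itH}Ae^{-itH}$. Lattice φ⁴ theory is the case where $\Lambda\subset\mathbb Z^D$, $V$ is quartic, and $-J$ is the lattice Laplacian.

Does information travel at finite speed in this model? The Lieb–Robinson theorem [1] does not apply, because the couplings are unbounded. Perturbation around the harmonic lattice fails, because $V''$ is unbounded.

### 1.2 Previous results

* Nachtergaele, Raz, Schlein and Sims [2] proved a linear cone for harmonic lattices and for certain bounded perturbations of them. The corresponding infinite-volume dynamics was constructed in [3]. The quartic potential is excluded.
* Lemm and Siebert [4] recently proved a Lieb–Robinson bound for lattice φ⁴. They assume that the state has bounded $m$-th energy moments at every site, with $m>D+1$ even. They obtain the cone $r\gtrsim|t|^{3m/(m-D-1)}$, polynomial decay outside it, and a thermodynamic limit for expectations in such states. They ask what the optimal cone is.
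* The preprint [5] announces polynomial and almost-linear cones for lattice φ⁴. Its full text was not available to me, so I compare only with that announcement.
* For the classical quartic lattice, the best bound I know is $r>t\log^\alpha t$, almost surely in equilibrium. It is due to Buttà, Caglioti, Di Ruzza and Marchioro [6], and improves the $t^{4/3}$ of Marchioro, Pellegrinotti, Pulvirenti and Triolo [7].

### 1.3 New results

Let $\operatorname{Op}(a)$ be the Weyl quantization of $a(q,p)$. Define the amplitude

$$\lambda(q,p)=\big(p^2/2+V(q)\big)^{1/2k}\asymp1+|q|+|p|^{1/k}.$$

For a positive function $m$ on $\mathbb R^2$, put

$$|a|_{m,n}=\max_{i+j\le n}\ \sup\ m^{-1}\lambda^{i+kj}\,|\partial_q^i\partial_p^ja|.$$

Let $\Sigma^s$ be the class of smooth $a$ with $|a|_{\lambda^s,n}<\infty$ for all $n$. The class $\Sigma^0$ contains all Schwartz functions.

**Theorem 1.** There are constants $C,v,\alpha>0$ and $n_0\in\mathbb N$, depending only on $V$ and $J_*$, with the following properties.

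Let $B$ be any bounded operator supported in a nonempty set $Y\subset\Lambda$. Let $\tau'$ be the dynamics of a second real symmetric matrix $J'$ satisfying (1), with $J'_{xy}=J_{xy}$ whenever $x,y\notin Y$. Put

$$\Delta_t(A)=\tau_t(A)B-B\tau'_t(A).$$

**(a)** For $a\in\Sigma^0$ and $x\in\Lambda$,
$$\|\Delta_t(\operatorname{Op}(a)_x)\|\le C\,|a|_{1,n_0}\|B\|\,e^{v|t|-d(x,Y)}.$$

**(b)** For $x,y\in\Lambda$, the field commutator, defined as a form on $\operatorname{Dom}H$, is bounded, and
$$\|[\tau_t(q_x),q_y]\|\le Ce^{v|t|-d(x,y)}.$$

**(c)** Let $A$ be any bounded operator supported in a nonempty set $X$ disjoint from $Y$. Put $E_X=\sum_{x\in X}h_x$ and $\epsilon=C|X|\,\|B\|\,e^{\alpha(v|t|-d(X,Y))}$. Then
$$\|E_X^{-1/2}\Delta_t(A)E_X^{-1/2}\|\le\epsilon\|A\|,\qquad
\|\Delta_t(A)E_X^{-1/2}\|\le\epsilon\big(\|A\|+\|E_X^{1/2}AE_X^{-1/2}\|\big).$$

Taking $J'=J$ gives commutator bounds. Taking $B=1$ and deleting the couplings between $Y$ and its complement approximates $\tau_t(A)$ by a strictly local observable.

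Parts (a) and (b) involve no state at all. Part (c) gives $|\operatorname{tr}\varrho\,\Delta_t(A)|\le\epsilon\|A\|\operatorname{tr}\varrho E_X$ for every density matrix $\varrho$. Compared with [4], the cone is linear, the tail is exponential, and the only hypothesis on the state is finite mean energy on $X$.

**Corollary 2.** Let $J$ satisfy (1) on $\mathbb Z^D$, with $d$ a positive multiple of the lattice distance. Let $\tau^\Lambda$ be the dynamics restricted to a finite set $\Lambda$. Let $\mathcal C$ be the set of quasi-local observables $A$ for which $\tau^\Lambda_t(A)$ converges in norm as $\Lambda\uparrow\mathbb Z^D$, locally uniformly in $t$. Then $\mathcal C$ is a C\*-algebra. It contains every $\operatorname{Op}(a)_x$ with $a\in\Sigma^0$, and hence the compact operators of every finite region. The limits form a one-parameter group of automorphisms of $\mathcal C$.

I do not optimize $v$, prove a lower bound on the speed, or claim norm continuity in $t$.

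### 1.4 Method

Jacquet, Mans and Rodolakis [8] bound the speed of a message in three steps. They restrict to *simple journeys*, which never revisit a node. They cut each journey into carrying and emitting segments, and dominate each segment by a weight independent of the others. They then sum a geometric series of Laplace transforms and read the speed from its pole.

Our last step (Section 6) solves a Volterra inequality by a similar series. The difficulty is to find segment weights that do not depend on the energy. Two facts make this possible.

*Carrying.* An oscillator of amplitude $R$ has frequency of order $R^{k-1}$, but this fast rotation is an isometry in action–angle variables. A neighbour of comparable or smaller amplitude changes the frequency only at a rate of order one.

*Emitting.* A neighbour of much larger amplitude exerts a large force. That force is nearly the time derivative of a bounded operator, so a momentum shift removes it. The neighbour may itself be driven by a still larger neighbour, so we build the shift recursively along simple journeys. Simplicity makes the shift commute with the site it is applied to, which preserves the canonical commutation relations.

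Several ingredients have precedents. Hairer and Mattingly [9] used such a momentum shift in classical chains. Recursion on a graph with visited sites deleted resembles Weitz's construction [10]. Self-avoiding paths appear in the Lieb–Robinson bounds of Chen and Lucas [11]. Discarding a norm-preserving term is standard; see [2].

## 2. One oscillator

Put $\nu=k-1\ge1$ and $\kappa=k+1\ge3$. Constants in $\lesssim$ depend only on $V$, $J_*$, fixed cutoff functions, and any displayed order of differentiation or decay. We write $a\prec m$, or $\operatorname{Op}(a)\prec m$, if $|a|_{m,n}\lesssim1$ for each $n$. For $S=\operatorname{Op}(a)$ we write $\partial_pS=\operatorname{Op}(\partial_pa)$, and likewise for $\partial_q$.

### 2.1 Symbol calculus

The metric $dq^2/\lambda^2+dp^2/\lambda^{2k}$ is slowly varying and temperate, with Planck function $\lambda^{-\kappa}$. The Weyl calculus [12, Theorems 18.5.4, 18.6.2, 18.6.3] gives two facts.

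* **(W1)** Operators with symbols in $\Sigma^s$ act continuously on $\mathcal S$ and $\mathcal S'$. For some $n$, $\|\operatorname{Op}(a)\|\lesssim|a|_{1,n}$.
* **(W2)** If $a\prec\lambda^s$ and $a'\prec\lambda^{s'}$, then $\operatorname{Op}(a)\operatorname{Op}(a')-\operatorname{Op}(aa')\prec\lambda^{s+s'-\kappa}$. Each seminorm of the remainder is bounded by a product of finite-order seminorms of $a$ and $a'$.

If $a\prec1$ is supported where $\lambda\asymp R$, then $a\prec(\lambda/R)^j$ for each fixed real $j$. We use this freely in (W2).

Write $L_0=i[h,\cdot]$ and $\dot a=p\,\partial_qa-V'\partial_pa$. Since $h$ is a polynomial, the Moyal expansion is finite:

$$L_0\operatorname{Op}(a)=\operatorname{Op}\Big(\dot a+\sum_{j\ge1}c_jV^{(2j+1)}\partial_p^{2j+1}a\Big).\tag{2}$$

If $a\prec m$, the sum is $\prec m\lambda^{\nu-2\kappa}$ and is supported in $\operatorname{supp}a$.

The operator $\rho=h^{-1}$ satisfies $\rho\prec\lambda^{-2k}$. Indeed, ellipticity gives a parametrix $P\prec\lambda^{-2k}$ with $Ph=1-T$, where $T$ has a kernel in $\mathcal S$. Then $\rho=P+TP^*+T\rho T^*$, and the last two terms have kernels in $\mathcal S$.

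### 2.2 Action–angle variables

At large energy, each level set of $\lambda$ is one periodic orbit. Let $\omega$ be its frequency and $\varphi$ its angle, measured from $\{q=0,p>0\}$, so that $\dot\varphi=\omega$. Let $\bar q$ be the orbit average of $q$. Put $\gamma=\omega^{-1}\int_0^\varphi(q-\bar q)\,d\varphi'$, so that $\dot\gamma=q-\bar q$.

**Lemma 3.** There is $R_0\ge1$ such that, on $\{\lambda\ge R_0/8\}$,
$$e^{i\varphi}\prec1,\qquad\omega\prec\lambda^\nu,\qquad\bar q\prec1,\qquad\gamma\prec\lambda^{1-\nu}.$$
For $R\ge R_0$, the map $(q/R,p/R^k)\mapsto z_R:=(\lambda/R)e^{i\varphi}$ is a diffeomorphism from $\{1/8\le\lambda/R\le8\}$ onto an annulus. All derivatives of this map and its inverse are bounded uniformly in $R$.

*Proof.* Put $\varepsilon=1/R$, $Q=q/R$ and $P=p/R^k$, and multiply time by $R^\nu$. The Hamiltonian becomes $P^2/2+\varepsilon^{2k}V(Q/\varepsilon)$, a polynomial in $(\varepsilon,Q,P)$. At $\varepsilon=0$ it is $P^2/2+cQ^{2k}$, whose positive level sets are regular closed orbits.

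By smooth dependence of flows and the implicit function theorem, the period and the energy–angle coordinates are jointly smooth up to $\varepsilon=0$ on compact annuli. Compactness gives uniform bounds. The average of $Q$ vanishes at $\varepsilon=0$ by symmetry, so it and its derivatives in $(Q,P)$ are $O(\varepsilon)$. Scaling back proves the lemma. ∎

### 2.3 Probes

Fix smooth cutoffs with values in $[0,1]$:

* $\eta=0$ on $(-\infty,\frac12]$ and $\eta=1$ on $[1,\infty)$;
* $\chi=1$ on $[\frac12,2]$, with support in $(\frac14,4)$;
* $\tilde\chi=1$ on $[\frac14,4]$, with support in $(\frac18,8)$.

Write $\eta_R=\eta(\lambda/R)$, and similarly $\chi_R$ and $\tilde\chi_R$. For $R\in\mathbb D=\{2^jR_0:j\ge0\}$ define

$$\Theta_R=\operatorname{Op}(\chi_R),\qquad\Omega_R=\operatorname{Op}(\tilde\chi_R\omega),\qquad Z_R=\operatorname{Op}(\chi_Rz_R).$$

Fix $K\ge1$ and put $w(s)=\min(s,K)$. Then $w$ is nondecreasing and $w(s)/s$ is nonincreasing. **All constants are independent of $K$.** Part (a) will use $K=1$, and part (b) will use $K\to\infty$.

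The *probes* are the following bounded operators:

* $\rho$, $\rho q\rho$ and $\rho p\rho$, to which we assign the scale $R_0$;
* the *energy probes* $w(R)R^\nu\Theta_R$ and $w(R)\Omega_R$, of scale $R\in\mathbb D$;
* the *angle probes* $w(R)Z_R$ and $w(R)Z_R^*$, of scale $R\in\mathbb D$.

A probe $G$ of scale $R$ satisfies

$$\partial_pG\prec w(R)/R\le1.\tag{3}$$

Let $O$ be a bounded operator on $L^2(\mathbb R)\otimes\mathcal K$, where $\mathcal K$ is any Hilbert space. Put $\mathfrak p(O)=\sup_G\|[G,O]\|\in[0,\infty]$. The next lemma says that the probes control all other symbols.

**Lemma 4.** There is $n_0$ such that, for all $a\in\Sigma^0$,
$$\|[\operatorname{Op}(a),O]\|\lesssim|a|_{w(\lambda),n_0}\,\mathfrak p(O).$$

*Proof.* It suffices to treat $\mathfrak p(O)\le1$. Let $(\mathrm P_s)$ be the statement that $\|[\operatorname{Op}(a),O]\|\lesssim|a|_{\lambda^s,n}$ for some $n$ and all $a\in\Sigma^s$. Each estimate below uses only finitely many seminorms of $a$.

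*Step 1: $(\mathrm P_{-5k-2})$ holds.* The identity
$$\rho[q,O]\rho=[\rho q\rho,O]-\rho q[\rho,O]-[\rho,O]q\rho$$
gives $\|\rho[q,O]\rho\|\lesssim1$. The same holds with $p$ in place of $q$.

Let $U(\zeta)=e^{i(\zeta_1q+\zeta_2p)}$. Conjugation by $U(\zeta)$ translates the polynomial $h$, so $\|hU(\zeta)\rho\|\lesssim\langle\zeta\rangle^{2k}$. Duhamel's formula gives
$$\rho[U(\zeta),O]\rho=i\int_0^1\big(\rho U(s\zeta)h\big)\big(\rho[\zeta_1q+\zeta_2p,O]\rho\big)\big(hU((1-s)\zeta)\rho\big)\,ds,$$
which has norm $\lesssim\langle\zeta\rangle^{4k+1}$.

Let $S\prec\lambda^{-5k-2}$ and write $S=\rho T\rho$, where $T=hSh\prec\lambda^{-k-2}$. The set $\{\lambda\le R\}$ has area $O(R^{k+1})$, so the symbol of $T$ and all its derivatives are integrable. Hence $T=\int f(\zeta)U(\zeta)\,d\zeta$ with $f$ rapidly decreasing. Each term of
$$[S,O]=\rho T[\rho,O]+\rho[T,O]\rho+[\rho,O]T\rho$$
therefore has norm $\lesssim1$.

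*Step 2: one shell.* Assume $(\mathrm P_s)$. Let $a\prec1$ be supported in $\{R/2\le\lambda\le2R\}$, with $R\in\mathbb D$. We claim that

$$\|[\operatorname{Op}(a),O]\|\lesssim w(R)^{-1}+R^{-\kappa-s}.\tag{4}$$

By Lemma 3, $a=a^\circ(z_R)$, where $a^\circ$ is supported in $\{\frac12\le|z|\le2\}$ and has uniformly bounded derivatives. Choose $\psi\in C_c^\infty((\frac12,2))$ with $\psi(1)=1$. Put $f(u,z)=\psi(u)a^\circ(z/u)$ on $\mathbb R\times\mathbb C=\mathbb R^3$. With $\Phi=(\chi_R,\chi_Rz_R)$ we have
$$a=f\circ\Phi=\int\hat f(\xi)e^{i\xi\cdot\Phi}\,d\xi,$$
where $\hat f$ decreases rapidly, uniformly in $R$.

Put $\phi=\xi\cdot\Phi$ and $T=\operatorname{Op}(\phi)$. Then $T$ is bounded and self-adjoint, and $\|[T,O]\|\lesssim|\xi|/w(R)$. The same bound holds for $\|[e^{iuT},O]\|$ when $|u|\le1$. Differentiating $e^{i(1-u)T}\operatorname{Op}(e^{iu\phi})$ gives
$$\operatorname{Op}(e^{i\phi})=e^{iT}+i\int_0^1e^{i(1-u)T}N_u\,du,\qquad N_u=\operatorname{Op}(\phi e^{iu\phi})-T\operatorname{Op}(e^{iu\phi}).$$
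By (W2), $N_u\prec R^{-\kappa}(\lambda/R)^j$ for $j=0$ and $j=s$, up to a power of $\langle\xi\rangle$ in each seminorm. So for some $n$,
$$\|N_u\|\lesssim\langle\xi\rangle^n,\qquad\|[N_u,O]\|\lesssim\langle\xi\rangle^nR^{-\kappa-s}.$$
The Leibniz rule and integration against $\hat f$ give (4).

*Step 3: induction.* Decompose
$$a=(1-\eta_{R_0})a+\sum_{R\in\mathbb D}a_R,\qquad a_R=(\eta_R-\eta_{2R})a.$$
The first term has fixed compact support and is covered by Step 1. Suppose that $(\mathrm P_s)$ holds with $s\le-2$, and let $a\prec\lambda^{s+1}$. By (4), the shells contribute at most a constant times $\sum_R(R^{s+1}+R^{1-\kappa})<\infty$. Thus $(\mathrm P_{s+1})$ holds. By induction, $(\mathrm P_{-1})$ holds.

*Step 4: the endpoint.* Let $a\prec w(\lambda)$, use the same decomposition, and put $S_R=\operatorname{Op}(a_R)$. Then $\|S_R\|\lesssim w(R)$, and (4) with $s=-1$ gives $\|[S_R,O]\|\lesssim1$. By (W2),
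$$S_R-\Theta_RS_R\Theta_R\prec R^{2-\kappa}\lambda^{-1}.$$
By $(\mathrm P_{-1})$, the commutators of these differences with $O$ are summable. Also, $\|[\Theta_R,O]\|\,\|S_R\|\lesssim R^{-\nu}$ is summable. For the remaining terms, Cauchy–Schwarz gives, for every finite sum,
$$\Big\|\sum_R\Theta_R[S_R,O]\Theta_R\Big\|\le\sup_R\|[S_R,O]\|\,\Big\|\sum_R\Theta_R^2\Big\|\lesssim1.$$
Here we used $\sum_R\chi_R^2\prec1$ and $\|\Theta_R^2-\operatorname{Op}(\chi_R^2)\|\lesssim R^{-\kappa}$. The partial sums of $\sum_RS_R$ are bounded and converge weakly to $\operatorname{Op}(\eta_{R_0}a)$, so the bound passes to the limit. ∎

We take $n_0$ large enough that (W1) also holds with $n=n_0$.

## 3. Lipschitz norms and momentum shifts

### 3.1 Setting

To treat $J$ and $J'$ together, we work on $L^2(\mathbb R^\Lambda)\otimes\mathbb C^2$ and put $\sigma=\operatorname{diag}(1,-1)$. From now on, $J_{xy}$ denotes the matrix $\operatorname{diag}(J_{xy},J'_{xy})$, and $H$ and $\tau_t$ refer to this doubled system. With $\mathbf B=B\otimes|1\rangle\langle2|$,

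$$[\tau_t(A),\mathbf B]=\Delta_t(A)\otimes|1\rangle\langle2|.\tag{5}$$

For $\Lambda'\subset\Lambda$, let $H_{\Lambda'}$ be the sum of the terms of $H$ whose sites lie in $\Lambda'$. Put $L_{\Lambda'}=i[H_{\Lambda'},\cdot]$ and $L=L_\Lambda$.

*Domains.* Let $\mathfrak B$ be the algebra of bounded operators on which conjugation by phase-space translations acts smoothly in norm. Its elements act continuously on $\mathcal S$. It contains $\operatorname{Op}(a)_x$ for $a\in\Sigma^0$. If $b=b^*\in\mathfrak B$, then Duhamel's formula shows that $e^{isb}\in\mathfrak B$, with seminorms growing polynomially in $s$.

The operators constructed below lie in $\mathfrak B$, and their commutators with unbounded operators are computed on $\mathcal S$. If $T\in\mathfrak B$ and $LT$ is bounded, then $\tau_t(T)=T+\int_0^t\tau_s(LT)\,ds$ strongly, because $\mathcal S$ is a core for $H$.

*Norms.* For bounded $O$, define
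$$\ell_x(O)=\sup\big\{\|[\operatorname{Op}(a)_x,O]\|:a\in\Sigma^0,\ |a|_{w(\lambda),n_0}\le1\big\}.$$
Let $\mathfrak p_x$ be the probe seminorm at site $x$. Lemma 4 and (W1) give

$$\ell_x(O)\lesssim\min\big(\mathfrak p_x(O),K\|O\|\big).\tag{6}$$

Put $\varepsilon_x=e^{-d(x,Y)}$ and
$$\mathcal N_x(O)=\max_ye^{-d(x,y)}\ell_y(O)+K\varepsilon_x\|[\sigma,O]\|.$$
Let $\operatorname{Lip}_x(T)$ be the least $c$ such that $\|[T,O]\|\le c\,\mathcal N_x(O)$ for all bounded $O$. For $R\ge1$ put
$$\|T\|_{x,R}=\|T\|+w(R)\operatorname{Lip}_x(T).$$
This norm is submultiplicative, by the Leibniz rule. For self-adjoint $b$ we have $\|e^{isb}\|_{x,R}\le1+|s|\,\|b\|_{x,R}$. The triangle inequality for $d$ gives $\|T\|_{x,R}\le e^{d(x,y)}\|T\|_{y,R}$.

The matrix $J_{xy}$ is scalar unless $x$ or $y$ lies in $Y$, in which case $d(x,Y)\le d(x,y)$. Therefore

$$\|[J_{xy},O]\|\le\|J_{xy}\|e^{d(x,y)}\varepsilon_x\|[\sigma,O]\|.\tag{7}$$

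With (1), this gives, for any operators $T_y$,

$$\Big\|\sum_yJ_{xy}T_y\Big\|_{x,R}\le4J_*\max_y\min\big(\|T_y\|_{x,R},\|T_y\|_{y,R}\big).\tag{8}$$

Finally, put $m_R=\min(1,\lambda/R)$. Since $m_R\le1$ and $w(R)m_R\le w(\lambda)$,

$$a\prec\delta m_R\quad\Longrightarrow\quad\|\operatorname{Op}(a)_x\|_{x,R}\lesssim\delta.\tag{9}$$

### 3.2 The one-site corrector

For real $R\ge R_0$, define the self-adjoint operator $g^R=\operatorname{Op}(\eta_R\gamma)$. Its symbol is $\prec R^{1-\nu}$ and is supported in $\{\lambda\ge R/2\}$. By (2),
$$L_0g^R=q+r^R.$$
The symbol of $r^R$ is $-(1-\eta_R)q-\eta_R\bar q$, plus a term $\prec1$ supported in $\{\lambda\ge R/2\}$. Hence

$$r^R\prec Rm_R,\qquad\partial_pr^R\prec m_R.\tag{10}$$

By (9), there is $C_0$, depending only on $V$, such that
$$\|g^R_x\|_{x,R}\le C_0R^{1-\nu},\qquad\|r^R_x\|_{x,R}\le C_0R.$$
Fix $\beta=4J_*(C_0+1)$.

### 3.3 Shifting a momentum

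Let $x\in\Lambda'\subset\Lambda$ and $F=\sum_{y\in\Lambda'\setminus x}J_{xy}q_y$. Let $b=b^*\in\mathfrak B$ act only on the sites of $\Lambda'\setminus x$ and on $\mathbb C^2$, and let it commute with $\sigma$. Put $r=L_{\Lambda'\setminus x}b-F$. We call $b$ *admissible at scale $R$* if

$$\|b\|_{x,R}\le\beta R^{1-\nu},\qquad\|r\|_{x,R}\le\beta R,\qquad\max_z\|[q_z,b]\|_{x,R}\le\beta.\tag{11}$$

For $S=\operatorname{Op}(a)_x$, put $S^b=e^{-iq_xb}Se^{iq_xb}$. This replaces $p_x$ by $p_x+b$, and it preserves products and adjoints.

For a real number $\mu$, the symbol of $S^\mu$ is $a(q,p+\mu)$. Multiply
$$a(q,p+\mu)-a(q,p)=\int_0^\mu\partial_pa(q,p+\mu')\,d\mu'$$
by a fixed compactly supported cutoff in $\mu$, equal to one near $[-\beta,\beta]$, and take the Fourier transform in $\mu$. This gives on-site operators $S_s$ such that $S^\mu=S+\int S_se^{is\mu}\,ds$ for $\mu$ near $[-\beta,\beta]$. By the spectral theorem,

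$$S^{\pm b}=S+\int S_se^{\pm isb}\,ds.\tag{12}$$

For unbounded $S$, (12) serves as the definition on $\mathcal S$. Bounded shifts of $p$ change $\lambda$ by a bounded factor. So for all the weights $m$ used below, and for every $N$,

$$\partial_pa\prec m\quad\Longrightarrow\quad S_s\prec\langle s\rangle^{-N}m.\tag{13}$$

**Lemma 5.** Let $b$ be admissible at scale $R$, let $S=\operatorname{Op}(a)_x$ with $a\in\Sigma^0$, and let $\delta>0$.

(i) If $\partial_pa\prec\delta m_R$, then
$$\|S^b-S\|_{x,R}+\max_z\|[q_z,S^b]\|_{x,R}\lesssim\delta.$$
In particular, $a\prec\delta m_R$ implies $\|S^b\|_{x,R}\lesssim\delta$.

(ii) If $a\prec\delta$, then $L_{\Lambda'}S^b=(L_0S)^b+\mathcal E$ with $\|\mathcal E\|_{x,R}\lesssim\delta R^2$. If $a$ is also supported in $\{\lambda\ge R/8\}$, then $\|\mathcal E\|_{x,R}\lesssim\delta R^{-\nu}$.

*Proof.* Write $e_s=e^{isb}$, so that $[T,e_s]=i\int_0^se_u[T,b]e_{s-u}\,du$. By (8) and (11), the norms $\|\cdot\|_{x,R}$ of $e_s$, $[q_z,e_s]$ and $[F,e_s]$ are all $\lesssim\langle s\rangle^3$.

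Part (i) follows from (9), (12) and (13), together with
$$[q_x,S^b]=i(\partial_pS)^b,\qquad[q_z,S^b]=\int S_s[q_z,e_s]\,ds\quad(z\ne x).$$

For (ii), split $H_{\Lambda'}=h_x+\frac12J_{xx}q_x^2+q_xF+H_{\Lambda'\setminus x}$. The four contributions are

$$\begin{aligned}
i[h_x,S^b]&=(L_0S)^b-b\,(\partial_qS)^b,\\
\tfrac i2J_{xx}[q_x^2,S^b]&=-J_{xx}\operatorname{Op}(q\,\partial_pa)^b,\\
i[q_xF,S^b]&=-(\partial_pS)^bF+i\int q_xS_s[F,e_s]\,ds,\\
L_{\Lambda'\setminus x}S^b&=(\partial_pS)^bF+i\int S_s\int_0^se_u\big([F,e_{s-u}]+re_{s-u}\big)\,du\,ds.
\end{aligned}$$

The first identity holds for a scalar shift $\mu$, because $h=h^\mu-\mu p-\mu^2/2$. It then holds for $b$ by the spectral theorem. The second is the exact Weyl formula for a quadratic. The third uses $[q_xF,T]=[q_x,T]F+q_x[F,T]$. For the fourth, use
$$L_{\Lambda'\setminus x}e_s=i\int_0^se_u(F+r)e_{s-u}\,du$$
and move $F$ to the right. The resulting term is $\int isS_se_s\,ds\,F=(\partial_pS)^bF$, as one sees by differentiating the scalar form of (12).

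**The two terms $(\partial_pS)^bF$, which contain the unbounded force, cancel.**

Let $\delta'=\delta R^{-\nu}$ under the support condition, and $\delta'=\delta R^2$ otherwise. In both cases,
$$R^{1-\nu}\partial_qa\prec\delta'm_R,\qquad\partial_pa\prec\frac{\delta'm_R}{\lambda+R}.$$
Thus $q\,\partial_pa\prec\delta'm_R$. By (13), both $RS_s$ and $q_xS_s$ are $\prec\delta'\langle s\rangle^{-N}m_R$; for the latter we use $q\operatorname{Op}(c)=\operatorname{Op}(qc+\frac i2\partial_pc)$. Now (i), (8), (9) and (11) bound every term of $\mathcal E$ by a constant times $\delta'$. ∎

## 4. Correctors along simple journeys

Fix a scale $R$. For $x\in\Lambda'\subset\Lambda$, define by induction on $|\Lambda'|$

$$b_{x,\Lambda'}=\sum_{y\in\Lambda'\setminus x}J_{xy}\,g_{y,\Lambda'\setminus x},\qquad g_{x,\Lambda'}=(g^R_x)^{b_{x,\Lambda'}}.\tag{14}$$

Unfolding (14) produces the tree of simple journeys in $\Lambda'$ that start at $x$. The next bounds do not depend on which sites have already been visited.

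**Proposition 6.** There is $M_0\ge R_0$, depending only on $V$ and $J_*$, such that for all real $R\ge M_0$ and all $x\in\Lambda'\subset\Lambda$, the operator $b_{x,\Lambda'}$ is admissible at scale $R$, and

$$\begin{gathered}
\|g_{x,\Lambda'}-g^R_x\|_{x,R}\le R^{-\nu},\qquad\max_z\|[q_z,g_{x,\Lambda'}]\|_{x,R}\le1,\\
\|L_{\Lambda'}g_{x,\Lambda'}-q_x\|_{x,R}\le(C_0+1)R.
\end{gathered}\tag{15}$$

*Proof.* We use induction on $|\Lambda'|$. By (12) and (14), the recursion preserves self-adjointness, membership in $\mathfrak B$, commutation with $\sigma$, and the required supports.

Assume (15) for $\Lambda'\setminus x$; this is vacuous if $\Lambda'=\{x\}$. Then $\|g_{y,\Lambda'\setminus x}\|_{y,R}\le(C_0+1)R^{1-\nu}$. For $b=b_{x,\Lambda'}$ we also have
$$r=\sum_{y\in\Lambda'\setminus x}J_{xy}\big(L_{\Lambda'\setminus x}\,g_{y,\Lambda'\setminus x}-q_y\big).$$
So (8) and the choice of $\beta$ give (11).

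Since $\partial_pg^R\prec R^{-2\nu}m_R$, Lemma 5(i) bounds the first two quantities in (15) by $CR^{-2\nu}$. Lemma 5(ii) gives
$$L_{\Lambda'}g_{x,\Lambda'}-q_x=(r^R_x)^b+\mathcal E,\qquad\|\mathcal E\|_{x,R}\lesssim R^{1-2\nu}.$$
By (10) and Lemma 5(i), the third quantity in (15) is at most $C_0R+C$. The constant $C$ depends only on $V$ and $J_*$, so $M_0=\max(R_0,C)$ closes the induction. ∎

We write $b_x^R$ for the operator $b_{x,\Lambda}$ constructed at scale $R$.

## 5. The weight of one segment

Let $M\ge M_0$. For a probe $G$ of scale $R$ at site $x$, define the *shifted probe*
$$\hat G=G^{\,b},\qquad b=b_x^{\max(R,M)}.$$
Put $\hat{\mathfrak p}_x(O)=\sup_G\|[\hat G,O]\|$, and define

$$\begin{aligned}
u(O)&=K\|[\sigma,O]\|+\max_x\varepsilon_x^{-1}\ell_x(O),\\
\hat u(O)&=K\|[\sigma,O]\|+\max_x\varepsilon_x^{-1}\min\big(\hat{\mathfrak p}_x(O),K\|O\|\big).
\end{aligned}$$

Both quantities are finite, and $\mathcal N_x(O)\le\varepsilon_xu(O)$. We first show that the shifted probes still control all observables.

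**Lemma 7.** If $M$ is large enough, depending only on $V$ and $J_*$, then $u(O)\lesssim\hat u(O)$ for all bounded $O$.

*Proof.* Constants in this proof are independent of $M$. Put $\Xi=\hat u(O)+u(O)/M$.

Let $G$ have scale $R>M$, and let $R'\in\{M,R\}$. Then $m_{R'}\ge1/8$ on the support of the symbol of $G$. So (3) and Lemma 5(i) give

$$\operatorname{Lip}_x\big(G^{b_x^{R'}}-G\big)\lesssim\frac{w(R)}{R\,w(R')}\le\frac1M.\tag{16}$$

Write $b=b_x^M$ and $\tilde\ell_x=\ell_x(e^{iq_xb}Oe^{-iq_xb})$. By definition,
$$\|[\operatorname{Op}(a)_x^b,O]\|\le|a|_{w(\lambda),n_0}\,\tilde\ell_x.$$
Probes of scale at most $M$ satisfy $G^b=\hat G$, and (16) handles the others. Hence (6) gives

$$\tilde\ell_x\lesssim\min\big(\hat{\mathfrak p}_x(O)+\mathcal N_x(O)/M,\ K\|O\|\big)\lesssim\varepsilon_x\Xi.\tag{17}$$

Next, consider (14) at scale $M$. Since $g^M\prec1$, we have $\|[g_{y,\Lambda},O]\|\lesssim\tilde\ell_y$. By (15), $\operatorname{Lip}_y(g_{y,\Lambda\setminus x}-g_{y,\Lambda})\le2/M$. Hence $\|[g_{y,\Lambda\setminus x},O]\|\lesssim\varepsilon_y\Xi$. We sum over $y$, using (1), (7) and $\varepsilon_y\le e^{d(x,y)}\varepsilon_x$, and obtain

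$$\|[b,O]\|\lesssim\varepsilon_x\Xi.\tag{18}$$

Now let $G$ have scale at most $M$. Shifting the formula (12) for $G^{-b}$ by $b$ gives
$$G=\hat G+\int(G_s)^be^{-isb}\,ds.$$
Here $G_s\prec\langle s\rangle^{-3}$, by (3) and (13). So (17) and (18) give
$$\|[G,O]\|\le\hat{\mathfrak p}_x(O)+C\varepsilon_x\Xi.$$
By (16), the same bound holds for probes of scale greater than $M$.

Now (6) gives $\ell_x(O)\lesssim\varepsilon_x\Xi$. Thus $u(O)\le C\hat u(O)+Cu(O)/M$, and it suffices to take $M\ge2C$. ∎

Fix such an $M$. From now on, constants may depend on it. By (3), (16) and Lemma 5(i), every probe satisfies

$$\operatorname{Lip}_x(\hat G-G)\lesssim1.\tag{19}$$

**Lemma 8.** For every probe $G$ at $x$, the operator $L\hat G$ is bounded. If $G$ is an angle probe of scale $R>M$, then, with $b=b_x^R$,
$$\operatorname{Lip}_x\big(L\hat G\mp i\,\Omega_R^b\,\hat G\big)\lesssim1,$$
where the upper sign is for $Z_R$ and the lower for $Z_R^*$. Every other probe satisfies $\operatorname{Lip}_x(L\hat G)\lesssim1$.

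*Proof.* If $G$ has scale at most $M$, then $G\prec1$ and $L_0G\prec1$. Since $m_M\ge1/M$, Lemma 5 at scale $M$ gives the claim.

Let $G$ have scale $R>M$. Its symbol is $\prec w(R)R^\nu$ and is supported in $\{R/8\le\lambda\le8R\}$. Lemma 5(ii) gives
$$\|L\hat G-(L_0G)^b\|_{x,R}\lesssim w(R).$$

The symbol $a$ of an energy probe satisfies $\dot a=0$. So (2) gives $L_0G\prec w(R)R^{2\nu-2\kappa}m_R$.

The symbol of an angle probe is $\prec w(R)$ and satisfies $\dot a=\pm i\tilde\chi_R\omega a$. So (2) and (W2) give
$$L_0G\mp i\Omega_RG\prec w(R)R^{\nu-\kappa}(\lambda/R)^j\qquad(j=0,1).$$

In both cases the error is $\prec w(R)m_R$. By Lemma 5(i), its shift has norm $\|\cdot\|_{x,R}\lesssim w(R)$. The lemma follows because $\operatorname{Lip}_x\le\|\cdot\|_{x,R}/w(R)$. ∎

## 6. Summing over journeys

**Proposition 9.** There is $v$, depending only on $V$ and $J_*$, such that for every bounded $O$,
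$$u(\tau_{-t}(O))\lesssim e^{v|t|}\,\hat u(O).$$

*Proof.* We take $t\ge0$; negative times are treated in the same way. Put $O_t=\tau_{-t}(O)$ and $U(t)=u(O_t)$. The function $U$ is bounded and lower semicontinuous. The norms $\|O_t\|$ and $\|[\sigma,O_t]\|$ are constant.

For a probe $G$ at $x$, put $f(t)=[\tau_t(\hat G),O]$, so that $\|f(t)\|=\|[\hat G,O_t]\|$. Unless $G$ is an angle probe of scale greater than $M$, Lemma 8 gives
$$\|f(t)\|\le I_x(t):=\hat{\mathfrak p}_x(O)+C\varepsilon_x\int_0^tU(s)\,ds.$$

For an angle probe of scale $R>M$, it gives
$$f'=\pm i\,\tau_t(\Omega_R^b)\,f\pm i\,[\tau_t(\Omega_R^b),O]\,\tau_t(\hat G)+e(t),\qquad\|e(t)\|\lesssim\varepsilon_xU(t).$$
The operator $\tau_t(\Omega_R^b)$ is bounded and self-adjoint. It is norm continuous in $t$, because $L\Omega_R^b$ is bounded. So the first term is removed by a unitary propagator and does not affect $\|f\|$.

The second term has norm $\lesssim I_x(t)$, because $\|\hat G\|\lesssim w(R)$ and $w(R)\Omega_R$ is an energy probe. Hence $\|f(t)\|\lesssim I_x(t)+\int_0^tI_x(s)\,ds$.

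Combining the two cases,
$$\hat{\mathfrak p}_x(O_t)\lesssim(1+t)\,\hat{\mathfrak p}_x(O)+\varepsilon_x\int_0^t(1+t-s)U(s)\,ds.$$
Take the minimum with $K\|O\|$, divide by $\varepsilon_x$, maximize over $x$, and apply Lemma 7. For a constant $C_1$ we obtain
$$U\le\hat u(O)\,\pi+\pi*U,\qquad\pi(t)=C_1(1+t).$$

The function $\pi$ is a weight for one segment, independent of the state and of the other segments. Since $U$ is bounded, iteration gives
$$U\le\hat u(O)\sum_{n\ge1}\pi^{*n},$$
where the $n$-th term accounts for journeys with $n$ segments. The Laplace transform of $\pi$ is $\tilde\pi(\theta)=C_1(\theta^{-1}+\theta^{-2})$. The transform of the sum is therefore
$$\frac{\tilde\pi(\theta)}{1-\tilde\pi(\theta)}=\frac{C_1(\theta+1)}{\theta^2-C_1\theta-C_1}.$$
It has two simple real poles. The sum is thus $\lesssim e^{vt}$, where $v$ is the positive pole. ∎

**Proof of Theorem 1(a).** Take $K=1$ and $O=\mathbf B$. For $x\notin Y$ we have $\ell_x(\mathbf B)=\mathfrak p_x(\mathbf B)=0$. Hence $u(\mathbf B)\lesssim\|B\|$, and (19) gives $\hat{\mathfrak p}_x(\mathbf B)\lesssim\varepsilon_x\|B\|$ for $x\notin Y$. For $x\in Y$, the minimum in the definition of $\hat u$ is at most $\|B\|$.

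Thus $\hat u(\mathbf B)\lesssim\|B\|$. Proposition 9 gives $\ell_x(\tau_{-t}(\mathbf B))\lesssim\|B\|e^{v|t|-d(x,Y)}$, which is (a) by (5). ∎

**Proof of Theorem 1(b).** Take $J'=J$, $Y=\{y\}$, $O=e^{isq_y}\otimes1$, and any $K$. By (3), $\mathfrak p_y(O)\lesssim|s|$. Also $[\sigma,O]=0$, and $\mathfrak p_x(O)=0$ for $x\ne y$. So (6) and (19) give $\hat u(O)\lesssim|s|$.

The self-adjoint operator $Q_K=\operatorname{Op}((1-\eta_K)q)_x$ satisfies $Q_K\prec w(\lambda)$, uniformly in $K$. By Proposition 9,
$$\|[\tau_t(Q_K),e^{isq_y}]\|\lesssim|s|\,e^{v|t|-d(x,y)}.$$
Divide by $|s|$ and let $s\to0$. This bounds the form $[\tau_t(Q_K),q_y]$ on $\operatorname{Dom}H$, uniformly in $K$.

It remains to let $K\to\infty$. We have $\|Q_Kh_x^{-1/2}\|^2=\|Q_K\rho_xQ_K\|\lesssim1$. Also $\operatorname{Dom}H\subset\operatorname{Dom}h_x^{1/2}\subset\operatorname{Dom}q_x$ for every $x$. For $\psi\in\operatorname{Dom}H$, the vectors $Q_K\psi$ are therefore bounded. They converge to $q_x\psi$ as distributions, and hence weakly. Since $e^{-itH}$ preserves $\operatorname{Dom}H$, the forms converge, and (b) follows. ∎

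## 7. Arbitrary observables and infinite volume

**Proof of Theorem 1(c).** Normalize $\|A\|=\|B\|=1$. Put
$$O=\tau_{-t}(\mathbf B),\qquad\delta=e^{v|t|-d(X,Y)},\qquad W=e^{-itH}E_X^{-1/2}.$$
Then $\|W\|\le1$, and we must bound $\|W^*[A,O]W\|$ and $\|[A,O]W\|$.

Let $R\ge M$. Let $\Pi'_x$ and $\Pi_x$ be the spectral projections of $h_x$ onto $[0,R^{2k+1}]$ and $[0,R^{2k+3}]$, respectively. Let $\Pi'\le\Pi$ be their products over $x\in X$.

*Step 1: high energies.* Let $S=\operatorname{Op}(\eta_R)_x$ and $b=b_x^R$. By (2) and Lemma 5, $\|S^b-S\|+\|LS^b\|\lesssim1/R$. Hence $\|\tau_t(S)-S\|\lesssim(1+|t|)/R$.

Since $\eta_R\prec\lambda/R$ and $1-\eta_R\prec(R/\lambda)^{2k}$, the calculus gives $\|Sh_x^{-1/2}\|\lesssim1/R$ and $\|h_x(1-S)\|\lesssim R^{2k}$. Therefore
$$\|SW\|\lesssim(1+|t|)/R,\qquad\|(1-\Pi'_x)(1-S)\|\lesssim1/R.$$
Summing over $x\in X$ gives

$$\|(1-\Pi)W\|\le\|(1-\Pi')W\|\lesssim|X|(1+|t|)/R.\tag{20}$$

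*Step 2: low energies.* Let $T=\Pi_xT\Pi_x$ be an on-site operator with $\|T\|\le2$. We claim that its symbol $a$ satisfies $|a|_{1,n_0}\lesssim R^N$ for a fixed $N$.

The supremum of a Weyl symbol is at most twice the trace norm of the operator. Each function $q^ip^j\partial_q^{i'}\partial_p^{j'}a$ is the symbol of a linear combination of operators $PTP'$, where $P$ and $P'$ are monomials in $q$ and $p$. Write
$$PTP'=(P\rho^n)(h^nTh^n)(\rho^nP').$$
For large $n$, the outer factors have square-integrable symbols and so are Hilbert–Schmidt. The middle factor has norm at most $2R^{2n(2k+3)}$. This proves the claim.

The projection $\Pi_x$ has finite rank on $L^2(\mathbb R)$. So the on-site unitaries that equal the identity on $\ker\Pi_x$ form a compact group. By the claim and part (a), each of them has a commutator with $O$ of norm $\lesssim R^N\delta$.

Average the conjugates of $O$ over the product of these groups, for $x\in X$. The average $O'$ satisfies $\|O-O'\|\lesssim|X|R^N\delta$. It commutes with all on-site operators $\Pi_xT\Pi_x$, and hence with $\Pi$ and $\Pi A\Pi$. Thus $\Pi[A,O']\Pi=0$, and

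$$\|\Pi[A,O]\Pi\|+\|[\Pi,O]\|\lesssim|X|R^N\delta.\tag{21}$$

*Step 3: conclusion.* By (20) and (21),
$$\|W^*[A,O]W\|+\|\Pi[A,O]W\|\lesssim|X|\big(R^N\delta+(1+|t|)/R\big).$$

For the second inequality in (c), note that $OW=W\mathbf B$, because $X\cap Y=\emptyset$. Hence
$$\|(1-\Pi)[A,O]W\|\le2\|(1-\Pi)AW\|+\|[\Pi,O]\|.$$
Inserting $\Pi'+(1-\Pi')$ to the right of $A$ gives
$$\|(1-\Pi)AW\|\le|X|^{1/2}R^{-1}\|E_X^{1/2}AE_X^{-1/2}\|+\|(1-\Pi')W\|.$$

Take $\alpha=1/(N+1)$ and $R=\delta^{-\alpha}$. If this $R$ is less than $M$, then (c) is trivial for large $C$. Otherwise the estimates above prove (c) with an extra factor $1+|t|$, which we absorb by increasing $v$. ∎

**Proof of Corollary 2.** The maps $\tau^\Lambda_t$ are isometric \*-automorphisms of the quasi-local algebra, so $\mathcal C$ is a C\*-algebra.

Let $x\in\Lambda\subsetneq\Lambda'$. Apply Theorem 1(a) in $\Lambda'$, with $Y=\Lambda'\setminus\Lambda$, $B=1$, and $J'$ obtained by deleting the couplings between $\Lambda$ and $Y$. For $A=\operatorname{Op}(a)_x$ this gives
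$$\|\tau^{\Lambda'}_t(A)-\tau^\Lambda_t(A)\|\le C|a|_{1,n_0}\,e^{v|t|-d(x,\mathbb Z^D\setminus\Lambda)}.$$
Hence $A\in\mathcal C$. Tensor products of operators with Schwartz symbols span a dense subspace of the compact operators of a finite region, so these compact operators also lie in $\mathcal C$.

Finally, for $A\in\mathcal C$ let $\tau_t(A)$ denote the limit. Then
$$\|\tau^\Lambda_s(\tau_t(A))-\tau^\Lambda_{s+t}(A)\|=\|\tau_t(A)-\tau^\Lambda_t(A)\|\to0,$$
uniformly in $s$. So $\tau_t(A)\in\mathcal C$ and $\tau_s\tau_t=\tau_{s+t}$. ∎

## References

1. E. H. Lieb, D. W. Robinson, *The finite group velocity of quantum spin systems*, Commun. Math. Phys. 28 (1972).
2. B. Nachtergaele, H. Raz, B. Schlein, R. Sims, *Lieb–Robinson bounds for harmonic and anharmonic lattice systems*, arXiv:0712.3820.
3. B. Nachtergaele, B. Schlein, R. Sims, S. Starr, V. Zagrebnov, *On the existence of the dynamics for anharmonic quantum oscillator systems*, arXiv:0909.2249.
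4. M. Lemm, O. Siebert, *On the lattice φ⁴ model: Lieb–Robinson bounds and digital quantum simulation*, arXiv:2611.41799.
5. *Polynomial and almost-linear light cones in lattice φ⁴ systems*, arXiv:2612.09592.
6. P. Buttà, E. Caglioti, S. Di Ruzza, C. Marchioro, *On the propagation of a perturbation in an anharmonic system*, J. Stat. Phys. 127 (2007).
7. C. Marchioro, A. Pellegrinotti, M. Pulvirenti, L. Triolo, *Velocity of a perturbation in infinite lattice systems*, J. Stat. Phys. 19 (1978).
8. P. Jacquet, B. Mans, G. Rodolakis, *Information propagation speed in mobile and delay tolerant networks*, arXiv:0903.1157.
9. M. Hairer, J. C. Mattingly, *Slow energy dissipation in anharmonic oscillator chains*, arXiv:0712.3884.
10. D. Weitz, *Counting independent sets up to the tree threshold*, STOC 2006.
11. C.-F. Chen, A. Lucas, *Operator growth bounds from graph theory*, Commun. Math. Phys. 385 (2021).
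12. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
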